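\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\bv}{\mathbf v}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Driven systems with growing gaps at arbitrary coupling:\\
almost sure stability and generic instability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider quantum systems with growing gaps under a smooth periodic force of arbitrary strength. We prove that, outside a set of frequencies of Hausdorff dimension zero, the Floquet spectrum is pure point and the energy is bounded in time. This applies to the $\delta'$ Wannier--Stark ladder with any coupling and any bounded periodic background. For that model the exceptional frequencies do occur: the spectrum is purely singular continuous on a dense $G_\delta$ set of them. This disproves the conjecture of Asch, Duclos and Exner that it is pure point at all frequencies. Furthermore, a frequency gives pure point spectrum for every smooth background if and only if it is resonant.
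\end{abstract}

\section{Introduction}

We ask at which frequencies a periodically driven quantum system with growing level spacings is stable. Two examples guide us. The first is the Wannier--Stark operator
\[
H_S=-\frac{d^2}{dx^2}+W(x)-Fx+\beta\sum_{p\in\bZ}\delta'(x-p)
\qquad\text{on }L^2(\bR),
\]
with $W$ of period one. It is the Floquet Hamiltonian of a ring threaded by a linearly growing flux, and the driving frequency is $\omega=F$. The second is
\[
H(t)=H_0+V(\omega t),
\]
where $V$ is bounded, smooth and $2\pi$-periodic, and the eigenvalues of $H_0$ satisfy $E_{n+1}-E_n\ge cn^\alpha$ with $\alpha>0$.

For both, absolutely continuous Floquet spectrum is known to be absent at any coupling. See \cite{AEL,Ex} for the first example and \cite{Ho,Ne1,Jo} for the second. Howland \cite{Ho} also obtained point spectrum almost surely after a random perturbation of the levels $E_n$. Bounds of order $t^\epsilon$ on the energy are available without smallness \cite{Ne2,Bo,MR}.

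For a given $H_0$, point spectrum and bounded energy have been obtained by the KAM method \cite{Be,DS,BG,DLSV,DSSV}. It requires a small perturbation, or a large frequency as in \cite{FM}, and it discards a set of frequencies of small positive measure. In this way Asch, Duclos and Exner \cite{ADE} treated the second example for small $V$, and $H_S$ for small $g=1/\beta>0$ and differentiable $W$, outside a set of measure $O(\sqrt g)$. For small $g$ they also proved that $H_S$ is pure point at the \emph{resonant} frequencies $F\in\pi^2\bQ$. This led them to conjecture that the spectrum is pure point whatever the arithmetic nature of the frequency.

On the other side, Hone, Ketzmerick and Kohn \cite{HKK} argued heuristically, with the coupling constant as parameter, that Floquet states exist almost everywhere but are destroyed on a dense null set. Singular continuous spectrum is known for some kicked systems with growing gaps \cite{Bou}, where the force is not smooth in time. The $\delta$ comb, whose gaps do not grow, behaves quite differently \cite{FL}.

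We remove the smallness assumptions and settle the conjecture. For a class of systems containing both examples, we prove pure point spectrum and bounded energy at every coupling, for all frequencies outside a set of Hausdorff dimension zero. For $H_S$, with any $\beta\neq0$ and any bounded $W$, we show that this set is residual: for generic $F$ there is no eigenvalue at all, and every state has unbounded energy. Finally, every $F\notin\pi^2\bQ$ is unstable in this sense for generic smooth $W$, whereas every $F\in\pi^2\bQ$ gives pure point spectrum for all $\beta$ and $W$. So no Diophantine condition on $F$ alone can guarantee point spectrum. We work with $C^\infty$ dependence on time, while several of the KAM results need only finitely many derivatives.

The stability proof uses no iteration of KAM type. In the Fourier representation the gaps act as barriers, an idea which goes back to \cite{AEL}. The eigenvalues of the boxes on the two sides of a barrier move with different speeds when $\omega$ varies, so they rarely come close. The Borel--Cantelli argument that follows is in the spirit of \cite{HKK} and of the elimination of double resonances in localization theory \cite{BoG}. The instability proof is a Baire category argument, as in the work of Gordon \cite{Go} and del Rio, Makarov and Simon \cite{DMS} on rank one perturbations. Here the obstruction to a persistent eigenvalue comes from oscillation theory.

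Section \ref{setting} describes the class of systems and their Floquet Hamiltonians. The stability result is Theorem \ref{stable} in Section \ref{nonres}. Section \ref{res} gives the essential spectrum of $H_S$ and treats the resonant frequencies. The instability result is Theorem \ref{unstable} in Section \ref{gen}.

\section{The problem and its Fourier representation}\label{setting}

{\bf Notations.} We put $\la x\ra=(1+x^2)^{1/2}$, $x_\pm=\max(\pm x,0)$ and $T=2\pi/\omega$. Indicator functions and spectral projections are written $\chi(\dots)$. The letters $C,c$ stand for positive constants whose values are unimportant.

Let $\cH,\cG$ be separable Hilbert spaces and let $H_0\ge1$ be self-adjoint in $\cH$. Its form domain $\cH_1$ has the norm $\|\phi\|_1=\|H_0^{1/2}\phi\|$ and the dual $\cH_{-1}$. We consider the form sum
\begin{equation}\label{H}
H(t)=H_0+\Gamma^*v(\omega t)\Gamma-\omega Y ,\qquad\omega>0 .
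\end{equation}
Here $\Gamma:\cH_1\to\cG$ is bounded with $\|\Gamma\phi\|\ge\|\phi\|$, the operator $Y$ on $\cH$ satisfies $0\le Y\le1$, and $v$ is a $2\pi$-periodic $C^\infty$ function with values in the bounded self-adjoint operators on $\cG$. None of these depends on $\omega$. Put
\[
\gamma(z)=\big\|\Gamma|H_0-z|^{-1/2}\big\|^2 .
\]
We say that the system has \emph{growing gaps} if, for some $d>0$ and $\epsilon\in(0,1)$,
\begin{enumerate}
\item[(G1)] $\operatorname{rank}\chi(H_0\le E)\le CE^d$ for $E\ge1$;
\item[(G2)] $\gamma(z)\le C|\operatorname{Im}z|^{-\epsilon}$ for $|\operatorname{Im}z|\ge1$;
\item[(G3)] for all large $E$, the interval $[E,2E]$ contains an interval of length $E^\epsilon$ on which $\gamma\le E^{-\epsilon}$.
\end{enumerate}

By (G2),
\begin{equation}\label{neg}
\gamma(-M)\le\gamma(iM)\le CM^{-\epsilon}\qquad(M\ge1).
\end{equation}
So the perturbation in (\ref{H}) is infinitesimally form bounded. A bound on the energy $\la\psi,H(t)\psi\ra$ of normalized states is therefore equivalent to a bound on $\|\psi\|_1$. By Kisy\'nski's theorem \cite{Ki}, \cite[Theorem II.27]{Si}, there is a unitary propagator $U(t,s)$ which preserves $\cH_1$, has norm at most $Ce^{C|t-s|}$ there, and solves the Schr\"odinger equation in $\cH_{-1}$ for data in $\cH_1$.

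Write $T$-periodic functions as $u(t)=\sum_pu_pe^{-ip\omega t}$ and identify them with elements of $\cK=\ell^2(\bZ;\cH)$. Let $(Nu)_p=pu_p$ and $(Su)_p=u_{p-1}$. The operators $H_0,\Gamma,Y$ act on each component. The Floquet Hamiltonian $-i\partial_t+H(t)$ becomes
\[
K=K_0+V,\qquad K_0=H_0-\omega N,\qquad V=\Gamma^*\bv\Gamma-\omega Y .
\]
Here $\bv$ is convolution with the Fourier coefficients $v_q$ of $v$, whose norms decay faster than any power of $|q|$.

To define $K$, let $\cQ=D(|K_0|^{1/2})$ with the graph norm. By (G2) we have $\|\Gamma|K_0\pm iM|^{-1/2}\|^2\le CM^{-\epsilon}$. Hence $K_0+V\pm iM$ are isomorphisms $\cQ\to\cQ^*$ for large $M$, and $K$ is self-adjoint on $\{u\in\cQ:(K_0+V)u\in\cK\}$. Moreover $S^*KS=K-\omega$ and, locally uniformly in $\omega$,
\begin{equation}\label{apriori}
\|u\|_\cQ+\|\Gamma u\|\le C(\|Ku\|+\|u\|),\qquad u\in D(K).
\end{equation}

{\bf Bounded perturbations.} Take $\Gamma=1$, $Y=0$ and $H_0=\sum E_nP_n\ge1$. Assume $E_{n+1}-E_n\ge cn^\alpha$ with $\alpha>0$, and that $\operatorname{rank}P_n$ is polynomially bounded. Then (G1) and (G2) are clear. There are $O(E^{1/(1+\alpha)})$ distinct eigenvalues below $2E$, so (G3) holds for $\epsilon<\alpha/(1+\alpha)$.

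\medskip
{\bf The $\delta'$ ladder.} Let $\beta\in\bR\setminus\{0\}$, $g=1/\beta$, $F>0$, and let $W\in L^\infty$ be real and of period one. The operator $H_S$ acts as $-u''+(W-Fx)u$ off $\bZ$. Its domain consists of all $u\in L^2(\bR)$ which are $H^2$ on each cell $(p,p+1)$, have $H_Su\in L^2$, and satisfy
\begin{equation}\label{bc}
u'(p+)=u'(p-)=:u'(p),\qquad u(p+)-u(p-)=\beta u'(p).
\end{equation}
Up to a reflection and a scaling of the period, this is the operator of \cite{ADE}.

Take $\cH=L^2(0,1)$ and let $H_0-1$ be the Neumann Laplacian, with eigenfunctions $e_0=1$ and $e_n=\sqrt2\cos\pi ny$. Let $\Gamma\phi=(\phi,\phi(0),\phi(1))$, let $Y$ be multiplication by $y$, and put $\omega=F$. The ring Hamiltonian has the quadratic form
\[
\int_0^1\big(|\phi'|^2+(W-Fy)|\phi|^2\big)\,dy+g\,|\phi(0)-e^{-iFt}\phi(1)|^2 ,
\]
which is of the type (\ref{H}). Since $\|\Gamma e_n\|^2\le5$, we have $\gamma(z)\le5\sum_n|\pi^2n^2+1-z|^{-1}$. It follows that $\gamma(z)=O(|\operatorname{Im}z|^{-1/2})$ for $|\operatorname{Im}z|\ge1$, and
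\begin{equation}\label{midgap}
\gamma(z)=O(n^{-1}\log n)\qquad\text{for }|z-\pi^2(n+\tfrac12)^2|\le n .
\end{equation}
So (G1)--(G3) hold with $\epsilon=1/3$.

With the identification $u_p(y)=u(p+y)$, integration by parts shows $K\subset H_S$. For $u\in D(H_S)$ one has, in the norm of a cell, $\|u'\|^2\le C(\la p\ra\|u\|^2+\|H_Su\|^2)$. Thus the Wronskian of two such functions is integrable against $\la x\ra^{-1/2}$. It has limits at $\pm\infty$, and these must vanish. Hence $H_S$ is symmetric, so $H_S=K$, and its eigenvalues are simple.

\medskip
We return to the general case and relate the energy to $N$. For $\phi\in\cH_1$ and $\eta\in C_c^\infty(\bR)$ put
\[
u^\eta(t)=\sum_{n\in\bZ}\eta(t+nT)\,U(t+nT,0)\phi .
\]

\begin{lemma}\label{energy}
Let $0\ne\eta\in C_c^\infty((0,T))$. Then $\|\la N\ra^{1/2}K^mu^\eta\|\le C_m\|\phi\|_1$ for all $m\ge0$, and for all $s\in\bR$
\[
c\|U(s,0)\phi\|_1\le\|\la N\ra^{1/2}e^{-isK}u^\eta\|+\|\phi\|\le C\|U(s,0)\phi\|_1 .
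\]
If the energy of $U(s,0)\phi$ is bounded, then $\phi$ and $u^\eta$ lie in the pure point subspaces of $U(T,0)$ and $K$ respectively.
\end{lemma}

{\bf Proof.} For any $\eta\in C_c^\infty(\bR)$, the function $u^\eta$ is square integrable over a period in $\cH_1$, and its derivative is square integrable in $\cH_{-1}$. By the Schwarz inequality
\[
\sum_p|p|\,\|u^\eta_p\|^2\le\sum_p\|u^\eta_p\|_1\|pu^\eta_p\|_{-1}\le C\|\phi\|_1^2 .
\]
In particular $u^\eta\in\cQ$. The Schr\"odinger equation gives $Ku^\eta=u^{-i\eta'}$, which proves the first bound and shows that $e^{-isK}u^\eta=u^{\eta(\cdot-s)}$.

For $\eta$ as in the statement, $\|H_0^{1/2}e^{-isK}u^\eta\|$ is thus comparable to $\|U(s,0)\phi\|_1$. By (\ref{apriori}), $\|e^{-isK}u^\eta\|_\cQ\le C\|\phi\|$. The two-sided bound follows from $H_0\le|K_0|+\omega|N|$ and $\omega|N|\le|K_0|+H_0$.

Finally, $H_0$ and $H_0+|N|$ have compact resolvents. So bounded energy makes both trajectories precompact, and a precompact trajectory lies in the pure point subspace \cite{EV}. \qed

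\section{Stability for almost all frequencies}\label{nonres}

\begin{theorem}\label{stable}
Let the system (\ref{H}) have growing gaps. There is a set $\cE\subset(0,\infty)$ of Hausdorff dimension zero such that the following holds for $\omega\notin\cE$.
\begin{enumerate}
\item[(i)] For all $\sigma\ge0$ and $A>0$ there is a constant $C$ such that
\[
\|\la N\ra^\sigma h(K)\la N\ra^{-\sigma}\|\le C\sup|h|
\]
for every Borel function $h$ supported in $[-A,A]$.
\item[(ii)] $\sup_{t\in\bR}|\la U(t,0)\phi,H(t)U(t,0)\phi\ra|\le C\|\phi\|_1^2$ for all $\phi\in\cH_1$.
\item[(iii)] $K$ and $U(T,0)$ have pure point spectrum.
\end{enumerate}
Furthermore, for every $\omega>0$ the spectral measure of $K$ is carried by a set of Hausdorff dimension zero.
\end{theorem}

Fix a compact interval $\Omega\subset(0,\infty)$ and a number $A\ge\max\Omega$, and put $\Pi=\chi(|K|\le A)$. The estimates in the next two lemmas are uniform in $\omega\in\Omega$. The first says that gaps are barriers.

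\begin{lemma}\label{barrier}
Fix $\kappa,C_0>0$. If $a\in\bZ$, $\ell\ge1$ and $\gamma(\omega p)\le C_0\ell^{-\kappa}$ for $|p-a|\le2\ell$, then for every $s>0$
\[
\|\chi(|N-a|\le\ell)\,\Gamma\Pi\|\le C_s\ell^{-s},
\]
with $C_s$ independent of $a$ and $\ell$.
\end{lemma}

{\bf Proof.} Put $m(r)=\|\chi(|N-a|\le r)\Gamma\Pi\|$. By (\ref{apriori}), $m(r)\le\|\Gamma\Pi\|\le C$. For $u\in\operatorname{Ran}\Pi$ and $|p-a|\le2\ell$,
\[
u_p=(H_0-\omega p)^{-1}\big[(Ku+\omega Yu)_p-\Gamma^*(\bv\Gamma u)_p\big].
\]
Both $\Gamma(H_0-z)^{-1}$ and $\Gamma(H_0-z)^{-1}\Gamma^*$ have norm at most $\gamma(z)$. Also $K\Pi=\Pi\,K\Pi$ and $\|K\Pi\|\le A$. Hence, for $r\le2\ell$ and any integer $k\ge1$,
\begin{align*}
m(r)&\le C_0\ell^{-\kappa}\Big[(A+\omega)m(r)+\|\bv\|\,m(r+\ell/k)+C\sum_{|q|>\ell/k}\|v_q\|\Big]\\
&\le C\ell^{-\kappa}m(r+\ell/k)+C_{k,s}\ell^{-s}.
\end{align*}
Apply this $k$ times, starting from $r=\ell$, with $k\kappa\ge s$. \qed

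By (\ref{neg}) the lemma applies with $a=-3\ell$ for large integers $\ell$. Summing over dyadic $\ell$ we get
\begin{equation}\label{left}
\|N_-^s\,\Gamma\Pi\|\le C_s\qquad(s>0).
\end{equation}

For large $j$ let $\Lambda_j$ be the centre of the interval given by (G3) for $E=4^j$, and put $a_j=\lfloor\Lambda_j/\omega\rfloor$. Call a sequence \emph{negligible} if it is $O(4^{-sj})$ for every $s$. Lemma \ref{barrier} shows that, with $\ell_j=c\,4^{\epsilon j}$ and $c$ small,
\begin{equation}\label{cut}
\|\chi(|N-a_j|\le\ell_j)\,\Gamma\Pi\|\quad\text{is negligible.}
\end{equation}

Consider the two boxes
\[
\chi_j^-=\chi(N<a_j),\qquad\chi_j^+=\chi(a_j<N<a_{j+1}).
\]
Let $K_j^\pm$ be the operator in $\operatorname{Ran}\chi_j^\pm$ obtained by restricting the form of $K$. Since $N\le C4^j$ on the boxes, (\ref{neg}) gives
\begin{equation}\label{lower}
K_j^\pm+C4^j\ge\tfrac12H_0+\omega|N| .
\end{equation}
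The form domain of $K_j^\pm$ is that of $H_0+|N|$ on the box, and it equals $\chi_j^\pm\cQ$. By (G1), $K_j^\pm$ has discrete spectrum, with at most $C4^{(d+1)j}$ eigenvalues in $(-\infty,2A]$. Let $P_j^\pm$ be its spectral projection for $[-2A,2A]$, extended by zero to $\cK$, and let $\Sigma_j^\pm$ be its spectrum in that interval.

\begin{lemma}\label{boxes}
The norm $\|(\chi_j^\pm-P_j^\pm)\Pi\|$ is negligible. So is $\|(K-e)\Pi\varphi\|$, uniformly over the normalized eigenvectors $\varphi$ of $K_j^\pm$ with eigenvalues $e\in\Sigma_j^\pm$.
\end{lemma}

{\bf Proof.} Write $\chi,P,K'$ for $\chi_j^\pm,P_j^\pm,K_j^\pm$. In the sense of forms,
\begin{equation}\label{inter}
\chi K\Pi=K'\chi\Pi+\Gamma^*X,\qquad X=\chi\bv(1-\chi)\Gamma\Pi .
\end{equation}
The norm of $X$ is negligible. Indeed, the sites outside the box within distance $\ell_j/2$ of it are controlled by (\ref{cut}), and the other sites by the decay of $v_q$.

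Let $G$ be the inverse of $K'$ on $\operatorname{Ran}(\chi-P)$, extended by zero. Then $\|G\|\le1/(2A)$, and $\|\Gamma G\|\le C2^j$ by (\ref{lower}). Applying $G$ to (\ref{inter}) gives
\[
(\chi-P)\Pi=G(\chi-P)\Pi\,K\Pi-(\Gamma G)^*X .
\]
The first term on the right has at most half the norm of the left side. This proves the first claim. For the second, (\ref{inter}) gives $\la\varphi,(K-e)\Pi f\ra=\la\Gamma\varphi,Xf\ra$, and $\|\Gamma\varphi\|\le C2^j$ by (\ref{lower}). \qed

{\bf Proof of Theorem \ref{stable}.} Take $A=\max\Omega$. Since $S^*KS=K-\omega$, other energy windows can be reached by translation.

\emph{The exceptional set.} For an integer $\tau\ge1$ let
\[
\cE_j(\tau)=\{\omega\in\Omega:\operatorname{dist}(\Sigma_j^-,\Sigma_j^+)<4^{-\tau j}\}.
\]
Split $\Omega$ into $O(4^j)$ intervals on which $a_j$ and $a_{j+1}$ are constant. On one of them, let $e_m^\pm(\omega)$ be the eigenvalues of $K_j^\pm$ in increasing order. The frequency enters $K_j^\pm$ only through $-\omega(N+Y)$. Now
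\[
N+Y\le a_j\ \text{ on the left box},\qquad N+Y\ge a_j+1\ \text{ on the right box}.
\]
By the min-max principle, $e_m^-(\omega)-e_n^+(\omega)-\omega$ is nondecreasing. So the set where $|e_m^--e_n^+|<4^{-\tau j}$ has diameter at most $2\cdot4^{-\tau j}$. Only indices $m,n\le C4^{(d+1)j}$ matter. Therefore $\cE_j(\tau)$ is covered by $C4^{(2d+3)j}$ intervals of that length, and $\limsup_j\cE_j(\tau)$ has Hausdorff dimension at most $(2d+3)/\tau$. It follows that
\[
\cE_\Omega=\bigcap_\tau\limsup_j\cE_j(\tau)
\]
has dimension zero. Let $\cE$ be the union of the sets $\cE_\Omega$ over $\Omega=[1/k,k]$, $k\ge2$.

\emph{Proof of (i).} Let $\omega\in\Omega\setminus\cE_\Omega$. There are $\tau$ and $j_1$ such that $\omega\notin\cE_j(\tau)$ for $j\ge j_1$. Let $h$ be supported in $[-A,A]$ with $|h|\le1$, so that $h(K)=\Pi h(K)\Pi$. For normalized eigenvectors $\varphi^\pm$ of $K_j^\pm$ with eigenvalues $e^\pm\in\Sigma_j^\pm$,
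\begin{align*}
(e^+-e^-)\la\varphi^+,h(K)\varphi^-\ra&=\la(e^+-K)\Pi\varphi^+,h(K)\varphi^-\ra\\
&\quad+\la\varphi^+,h(K)(K-e^-)\Pi\varphi^-\ra .
\end{align*}
The right side is negligible by Lemma \ref{boxes}, and $|e^+-e^-|\ge4^{-\tau j}$. There are $O(4^{2(d+1)j})$ pairs in the eigenbases, so $\|P_j^+h(K)P_j^-\|$ is negligible. By Lemma \ref{boxes} and (\ref{cut}), so is $\|B_jh(K)\chi_j^-\|$, where $B_j=\chi(a_j\le N<a_{j+1})$. All this is uniform in $h$.

Redefine $B_{j_1-1}=\chi_{j_1}^-$, so that $\sum_{j\ge j_1-1}B_j=1$. Taking adjoints as well, we have for all $s$
\[
\|B_jh(K)B_k\|\le C_s4^{-s\max(j,k)}\qquad(j\ne k).
\]
Hence $\|\Xi^\sigma h(K)\Xi^{-\sigma}\|\le C$ for the weight $\Xi=\sum4^jB_j$, which is comparable to $1+N_+$. Together with (\ref{left}) this proves (i) for our $A$.

Conjugation with $S^l$ shows that for $h$ supported in $[l\omega,(l+1)\omega]$ the bound in (i) holds with the constant $C\la l\ra^{2\sigma}$. This gives (i) for all $A$.

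\emph{Proof of (ii) and (iii).} Apply the last bound to the pieces of the function $e^{-isE}(E+i)^{-m}$ and sum over $l$. For integers $m>2\sigma+1$ we obtain
\begin{equation}\label{moments}
\sup_s\|\la N\ra^\sigma e^{-isK}u\|\le C\|\la N\ra^\sigma(K+i)^mu\| .
\end{equation}
With $\sigma=1/2$, $m=3$ and $u=u^\eta$, Lemma \ref{energy} gives (ii). It also gives (iii), because $\cH_1$ is dense in $\cH$ and the vectors $u^\eta$ are total in $\cK$.

\emph{The spectral measure.} Let $\omega\in\Omega$ be arbitrary and let $Z_j$ be the $4^{-\tau j}$-neighbourhood of $\Sigma_j^-$. Put $Z=[-A,A]\setminus\bigcup_{j\ge k}Z_j$ for some large $k$. For $j\ge k$ and an eigenvector $\varphi$ of $K_j^-$ with eigenvalue $e\in\Sigma_j^-$,
\[
\|\chi(K\in Z)\varphi\|\le4^{\tau j}\|(K-e)\Pi\varphi\| .
\]
By Lemma \ref{boxes}, $\|\chi(K\in Z)\chi_j^-\|\to0$. Since $\chi_j^-\to1$ strongly, $\chi(K\in Z)=0$. So the spectral measure on $[-A,A]$ is carried by $\limsup_jZ_j$, a set of dimension at most $(d+1)/\tau$. Intersect these sets over $\tau$ and translate. \qed

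\begin{corollary}\label{examples}
Outside a set of frequencies of Hausdorff dimension zero, the Floquet spectrum is pure point and every state of finite energy keeps bounded energy, for
\begin{enumerate}
\item[(1)] the $\delta'$ ladder and the driven ring, with any $\beta\ne0$ and any real periodic $W\in L^\infty$;
\item[(2)] $H_0+V(\omega t)$ with any bounded self-adjoint $2\pi$-periodic $V$ of class $C^\infty$, if $E_{n+1}-E_n\ge cn^\alpha$, $\alpha>0$, and the multiplicities are polynomially bounded.
\end{enumerate}
In case (1) every eigenfunction of $H_S$ satisfies $\la x\ra^\sigma u\in L^2$ for all $\sigma$.
\end{corollary}

{\bf Proof.} Both systems were shown in Section \ref{setting} to have growing gaps. For the last claim, take $h$ in (i) to be the indicator of the eigenvalue, which is simple, and apply $h(K)$ to a compactly supported function not orthogonal to $u$. \qed

\begin{remark}\rm
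Case (2) contains $H_0=1-\Delta$ on a circle or a sphere. If $V$ is a real potential which is smooth in space and time, then for $\omega\notin\cE$ all Sobolev norms of smooth solutions are bounded. Indeed, $u^\eta$ is then smooth, so $\sup_s\|\la N\ra^\sigma H_0^ke^{-isK}u^\eta\|$ is finite for $k=0$ and all $\sigma,\eta$, by (\ref{moments}). It is finite for all $k$ by induction, because $H_0=K+\omega N-V$, $Ku^\eta=u^{-i\eta'}$, and $V$ is bounded on $D(\la N\ra^\sigma H_0^k)$. One concludes as in Lemma \ref{energy}.
\end{remark}

\section{Stability for resonant frequencies}\label{res}

From now on we consider the $\delta'$ ladder, $K=H_S$. The following formula was conjectured in \cite{AEL,Ex} and proved in \cite{ADE} for small $g$ and resonant $F$. Like \cite{ADE} we use a compactness argument, but we apply it to $K$ directly.

\begin{theorem}\label{essential}
For all $\beta\ne0$, $F>0$ and real periodic $W\in L^\infty$,
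\[
\sigma_{ess}(H_S)=\overline{\Big\{\pi^2n^2+\frac4\beta+\int_0^1W-\frac F2+Fm:\ n,m\in\bZ\Big\}} .
\]
If $F\in\pi^2\bQ$, the spectrum is pure point. Otherwise it is the whole real line.
\end{theorem}

{\bf Proof.} Let $Q_n$ be the projection onto $\ell^2(\bZ)\otimes e_n$. The operator $V_d=\sum_nQ_nVQ_n$ is bounded, since $\|\Gamma e_n\|^2\le5$. Put $K_d=K_0+V_d=\bigoplus_nK_n$. For $n\ge1$,
\[
K_n=\pi^2n^2+4g+\la e_n,We_n\ra-\tfrac F2-FN-2g(-1)^n(S+S^*).
\]
In the variable $t$ the last term is a potential of mean zero, and a periodic gauge transformation removes it. By the Riemann--Lebesgue lemma,
\begin{equation}\label{ladder}
\sigma(K_n)=\pi^2n^2+4g+\int_0^1W-\tfrac F2+o(1)+F\bZ\qquad(n\to\infty).
\end{equation}
Each $K_n$, including $K_0+V_d$ restricted to $\operatorname{Ran}Q_0$, has simple discrete spectrum. Modulo $F$, the sequence $\pi^2n^2$ is periodic if $F\in\pi^2\bQ$, and equidistributed otherwise by Weyl's theorem. So $\sigma_{ess}(K_d)$ is the set in the statement. It is discrete in the first case and equal to $\bR$ in the second.

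We claim that
\begin{equation}\label{compact}
V-V_d:\cQ\to\cQ^*\quad\text{is compact.}
\end{equation}
Let $n(p)$ minimize $|\pi^2n^2+1-Fp|$, and let $Q$ be the projection which keeps at each site $p$ only the mode $e_{n(p)}$. Put $D=(|K_0|+1)^{-1/2}$. The operator $\Gamma(1-Q)D$ is a direct sum over $p$ of operators whose squared Hilbert--Schmidt norms are at most
\[
5\sum_{n\ne n(p)}\big(|\pi^2n^2+1-Fp|+1\big)^{-1}.
\]
This tends to zero as $|p|\to\infty$. So $\Gamma(1-Q)D$ and $(1-Q)D$ are compact. As $\Gamma D$ is bounded, $D(V-V_d)D$ equals $DQ(V-V_d)QD$ up to a compact operator.

Now $Q(V-V_d)Q$ is bounded, and it only connects neighbouring sites $p,p'$ with $n(p)\ne n(p')$. Along these sites $|\pi^2n(p)^2+1-Fp|\to\infty$. This proves (\ref{compact}).

By (\ref{compact}), the resolvents of $K$ and $K_d$ differ by a compact operator, so the essential spectra agree. For $F\in\pi^2\bQ$ the spectrum of $K$ is countable, hence pure point. \qed

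\section{Instability for generic parameters}\label{gen}

\begin{theorem}\label{unstable}
Let $\beta\ne0$.
\begin{enumerate}
\item[(i)] For every real periodic $W\in L^\infty$, the set of $F$ for which $H_S$ has no eigenvalue is a dense $G_\delta$ in $(0,\infty)$.
\item[(ii)] For every $F\notin\pi^2\bQ$, the set of $W$ for which $H_S$ has no eigenvalue is a dense $G_\delta$ in $C^\infty(\bR/\bZ;\bR)$.
\end{enumerate}
For these parameters the spectrum of $H_S$ is $\bR$ and is purely singular continuous, and every nonzero state $\phi\in\cH_1$ of the ring has unbounded energy.
\end{theorem}

The last sentence follows from the absence of eigenvalues, Theorems \ref{stable} and \ref{essential}, and Lemma \ref{energy}. We prepare the proofs of (i) and (ii) together.

For a real unit vector $f\in L^2(\bR)$ and an integer $A$, let $\cA(f,A)$ be the set of pairs $(F,W)$ for which $H_S$ has an eigenvalue $E\in[-A,A]$ with a real eigenfunction $u$ such that
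\[
\la f,u\ra=1,\qquad\|u\|^2\le\tfrac43 .
\]
By Bessel's inequality and the simplicity of eigenvalues, $E$ and $u$ are unique.

Take a sequence in $\cA(f,A)$ which converges in $(0,\infty)\times L^\infty$. The $L^2$ norm of a solution controls its Cauchy data. So along a subsequence the eigenvalues converge, and the eigenfunctions converge weakly, and in $C^1$ on each cell, to an $L^2$ solution of the limiting equation. Hence $\cA(f,A)$ is closed. By uniqueness, $E$ and the Cauchy data of $u$ are continuous on it, and $u$ is weakly continuous.

Let $f$ run through a countable dense set of real unit vectors. The sets $\cA(f,A)$ then cover exactly the parameters for which there is an eigenvalue. By Baire's theorem, it suffices to show that their sections at fixed $W$, or at fixed $F\notin\pi^2\bQ$, have empty interior.

We use Pr\"ufer variables $(u,u')=R(\sin\theta,\cos\theta)$, and values at integers always mean right limits. At an integer the angle is continued along the path $(u(p-)+s\beta u'(p),u'(p))$, $0\le s\le1$. It then jumps by less than $\pi$, and the jump preserves the order of angles and commutes with the shift by $\pi$. Along a path of parameters we choose $\theta(0)$ continuously, which makes every $\theta(p)$ continuous.

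For solutions $u,\tilde u$ with parameters $(F,W,E)$ and $(\tilde F,\tilde W,\tilde E)$, the Wronskian $u'\tilde u-u\tilde u'$ is continuous. Its derivative is $\Delta u\tilde u$, where
\[
\Delta=\tilde E-E+(\tilde F-F)x-(\tilde W-W).
\]
For eigenfunctions it vanishes at $-\infty$, by (\ref{left}) and (\ref{bc}). Hence
\begin{equation}\label{wronski}
R\tilde R\sin(\tilde\theta-\theta)\big|_p=\int_{-\infty}^p\Delta\,u\tilde u\,dx .
\end{equation}

{\bf Proof of (i).} Suppose that $(F,W)\in\cA(f,A)$ for all $F$ in a nondegenerate compact interval $\Omega$. We may assume $A\ge\max\Omega$. We show that $\theta(p)$ is nonincreasing in $F$, and then that this is impossible.

\emph{H\"older continuity.} Let $\delta=|\tilde F-F|$ be small and choose $j$ with $4^j$ comparable to $\delta^{-1/2}$. The cuts $a_j$ for $F$ and $\tilde F$ differ by at most $2$. At $p=a_j(F)$, the left side of (\ref{wronski}) is therefore $O(4^{-j})$, by (\ref{cut}) and (\ref{bc}). By (\ref{left}), $\int_{-\infty}^p|xu\tilde u|\le C4^j$.

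The vectors $u-f$ and $\tilde u-f$ are orthogonal to $f$ and have squared norms at most $1/3$. So $\int_{-\infty}^pu\tilde u\ge1/2$ for large $p$, uniformly on $\Omega$. We conclude that
\[
|\tilde E-E|\le C(4^j\delta+4^{-j})\le C\delta^{1/2}.
\]
Now fix any $p$. The amplitude $R(p)$ is bounded below on $\Omega$ by continuity. So (\ref{wronski}) shows that $\theta(p)$ is also H\"older continuous in $F$, with exponent $1/2$.

\emph{Monotonicity.} Let $F\in\Omega\setminus\cE$. By Corollary \ref{examples}, $xu\in L^2$. So $u$ lies in the domain of the operator with field $\tilde F$, and $\int_\bR\Delta u\tilde u=0$. Let $\tilde F\to F$ and use weak continuity. This gives $dE/dF=-\bar x$, where $\bar x=\la u,xu\ra/\|u\|^2$, and then by (\ref{wronski})
\[
R(p)^2\,\frac{d\theta(p)}{dF}=\int_{-\infty}^p(x-\bar x)u^2\,dx<0 .
\]
The sign holds because the integral, as a function of its upper limit, decreases strictly from $0$ up to the point $\bar x$ and then increases strictly back to $0$.

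Since $\cE$ has dimension zero, its image under the H\"older function $F\mapsto\theta(p;F)$ is a Lebesgue null set. Suppose $\theta(p;F_1)<\theta(p;F_2)$ for some $F_1<F_2$ in $\Omega$. Choose an intermediate value outside that image, and let $F$ be the last point of $[F_1,F_2]$ at which it is taken. Then $F\notin\cE$, but the derivative at $F$ cannot be negative. This contradiction shows that $\theta(p;\cdot)$ is nonincreasing for every $p$.

\emph{Counting zeros.} By Sturm comparison, $u$ has $\sqrt{Fq}/\pi+O(1)$ zeros in the cell $(q,q+1)$, $q\ge0$. The jumps of $\theta$ are bounded, so
\[
\theta(p;F)=\tfrac23\sqrt F\,p^{3/2}+O(p)\qquad(p\to\infty).
\]
For $F_1<F_2$ this gives $\theta(p;F_2)-\theta(p;F_1)\to+\infty$, a contradiction. \qed

For (ii) we must be able to move an eigenvalue relative to the ladders (\ref{ladder}), which asymptotically depend only on the mean of $W$. The next lemma provides this.

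\begin{lemma}\label{density}
Let $F\notin\pi^2\bQ$ and let $u$ be a real eigenfunction of $H_S$. Then $\varrho(y)=\sum_pu_p(y)^2$ is not almost everywhere constant on $(0,1)$.
\end{lemma}

{\bf Proof.} Let $E$ be the eigenvalue and put
\begin{gather*}
M_n=\{p:\pi^2(n-\tfrac12)^2\le Fp<\pi^2(n+\tfrac12)^2\},\\
\cS=\{n\ge2:\operatorname{dist}(E,\sigma(K_n))\ge F/4\}.
\end{gather*}
By (\ref{ladder}) and equidistribution, $\cS$ has density $1/2$. We first show that
\begin{equation}\label{mass}
n\,\|\chi(N\in M_n)u\|\to0\qquad(n\to\infty,\ n\in\cS).
\end{equation}
If not, take a subsequence on which this quantity is bounded below, and let $\xi_n$ be $\chi(N\in M_n)u$ normalized. We have
\[
(K-E)\chi(N\in M_n)u=\Gamma^*[\bv,\chi(N\in M_n)]\Gamma u .
\]
By (\ref{midgap}), Lemma \ref{barrier} applies with $\ell=cn$ at both ends of $M_n$. So $(K-E)\xi_n\to0$ in $\cQ^*$. Hence $\xi_n$ is bounded in $\cQ$, and it tends weakly to zero. By (\ref{compact}), $(K_d-E)\xi_n\to0$ in $\cQ^*$, that is, $(K_d-E)(K_d-i)^{-1}\xi_n\to0$ in $\cK$. Since $n\in\cS$, this forces $Q_n\xi_n\to0$. On the other hand $|H_0-FN|\ge cn$ on the range of $(1-Q_n)\chi(N\in M_n)$, so the bound in $\cQ$ gives $(1-Q_n)\xi_n\to0$. This contradicts $\|\xi_n\|=1$ and proves (\ref{mass}).

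Let $\mu_n=\pi^2n^2+O(1)$ be the $n$th Dirichlet eigenvalue of $-d^2/dy^2+W-Fy$ on $(0,1)$. Let $\zeta_1,\zeta_2$ be the solutions at this energy with Cauchy data $(1,0)$ and $(0,1)$ at $y=0$. The product $\Phi_n=\zeta_1\zeta_2$ vanishes at both ends, and $\zeta_1(1)\zeta_2'(1)=1$.

The standard asymptotics \cite[Chapters 1 and 2]{PT} show that $\Phi_n'$ and $\zeta_2'(1)$ are bounded uniformly in $n$. With $k=\sqrt{\mu_n}$ and $b=\int_0^1(W-Fy)\,dy$, they also give $k^2=\pi^2n^2+b+o(1)$ and
\[
\zeta_1'(1)=-k\sin k+\tfrac b2\cos k+o(1)=o(1).
\]
Thus $\tau_n:=\zeta_1'(1)\zeta_2'(1)\to0$.

Put $\delta_p=E+Fp-\mu_n$ and $\alpha_i=u_p'\zeta_i-u_p\zeta_i'$. Then $\alpha_i'=-\delta_pu_p\zeta_i$, so
\[
(\alpha_1\alpha_2)'=-\delta_p\big((u_p^2)'\Phi_n-u_p^2\Phi_n'\big).
\]
Integration gives
\begin{equation}\label{identity}
2\delta_p\int_0^1u_p^2\,\Phi_n'=r_p+\tau_nu_p(1)^2,\qquad r_p=u_p(0)u_p'(0)-u_p(1)u_p'(1).
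\end{equation}
By (\ref{apriori}) and (\ref{bc}), the numbers $b_p=|r_p|+u_p(1)^2$ are summable, and
\[
\sum_pr_p=\beta\sum_pu'(p)^2\ne0 .
\]
Indeed, if all $u'(p)$ vanished, then each $u_p$ would solve a Neumann problem at energy $E+Fp$. So $u_p$ would vanish for very negative $p$, and $u$ would be zero.

Suppose now that $\varrho$ is constant. Then
\begin{equation}\label{zero}
\sum_p(-2\mu_n)\int_0^1u_p^2\,\Phi_n'=0\qquad\text{for all }n.
\end{equation}
We split this sum into three parts.

If $Fp\notin(\mu_n/2,2\mu_n)$, the factor $-\mu_n/\delta_p$ is bounded, and it tends to $1$ for fixed $p$. By (\ref{identity}) and dominated convergence, these terms sum to $\sum_pr_p+o(1)$.

The terms with $p\in M_n$ contribute $O(n^2\|\chi(N\in M_n)u\|^2)$. This tends to zero along $\cS$, by (\ref{mass}).

For the remaining $p$ we have $|\delta_p|\ge cn(1+|n-\sqrt{Fp}/\pi|)$. Their contribution is at most a constant times
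\[
\varepsilon_n=\sum_{\mu_n/2<Fp<2\mu_n}\frac{n\,b_p}{1+|n-\sqrt{Fp}/\pi|}.
\]
Summing first over $n$ shows that $\sum_n\varepsilon_n/(n\log n)\le C\sum_pb_p<\infty$. But $\sum_{n\in\cS}1/(n\log n)=\infty$, so $\varepsilon_n\to0$ along a subsequence of $\cS$. On that subsequence (\ref{zero}) gives $\sum_pr_p=0$, a contradiction. \qed

{\bf Proof of (ii).} Suppose that $(F,W)\in\cA(f,A)$ for all $W$ in a nonempty open subset of $C^\infty(\bR/\bZ;\bR)$. On this Baire space $\|u\|$ is lower semicontinuous, so it has a point of continuity $W_0$. At $W_0$ the eigenfunction $u$ is continuous in norm.

By Lemma \ref{density} there is a smooth real periodic $w$ of mean zero with $\la u,wu\ra=\|u\|^2$ at $W_0$. Consider $W_t=W_0+tw$. The identity $\int_\bR\Delta u\tilde u=0$ and weak continuity show that $E(t)$ is differentiable, with $E'=\la u,wu\ra/\|u\|^2$. Hence $E'\ge3/4$ on some interval $[0,t_0]$.

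On a cell with large $p$, every real solution $\psi$ has the form
\[
\text{const}\cdot\big(\cos(\sqrt{Fp}\,y+\alpha)+O(p^{-1/2})\big),
\]
uniformly for $t\in[0,t_0]$ and bounded energies. Since $w$ has mean zero, there is an integer $a$ such that all these solutions satisfy
\begin{equation}\label{cell}
\Big|\int_p^{p+1}w\psi^2\Big|\le\frac14\int_p^{p+1}\psi^2\qquad(p\ge a).
\end{equation}
By (\ref{wronski}) and (\ref{cell}), for $p\ge a$,
\[
R(p)^2\,\partial_t\theta(p)=\int_{-\infty}^p(E'-w)u^2=-\int_p^\infty(E'-w)u^2\le0 .
\]
So $\theta(p;t_0)\le\theta(p;0)$.

Let $\vartheta(p;t,e)$ be the Pr\"ufer angle of the solution $\psi$ with potential $W_t$, energy $e$ and $\vartheta(a)=0$. The flow preserves the order of angles and commutes with the shift by $\pi$. So $\vartheta(p;t,E(t))-\theta(p;t)$ is bounded uniformly in $p$, and therefore
\[
\vartheta(p;t_0,E(t_0))-\vartheta(p;0,E(0))\le C\qquad(p\ge a).
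\]
Along the path $e=E(t)+(t_0-t)/4$, the derivative of $\vartheta(p)$ is a positive multiple of $\int_a^p(E'-\frac14-w)\psi^2$. This is nonnegative by (\ref{cell}). Consequently
\[
\vartheta(p;0,E(0)+t_0/4)-\vartheta(p;0,E(0))\le C\qquad(p\ge a).
\]

By Sturm's oscillation theorem, the problems on $(a,p)$ with potential $W_0$ and conditions $\psi(a+)=0$, $\psi(p-)+\beta\psi'(p)=0$ have a bounded number of eigenvalues in $J=(E(0),E(0)+t_0/4)$. As $p\to\infty$ they converge in the strong resolvent sense to the Dirichlet problem on $(a,\infty)$, because $+\infty$ is in the limit point case. So that problem has no essential spectrum in $J$. The problem on $(-\infty,a)$ has discrete spectrum, by (\ref{lower}), and cutting the line at $a$ changes the resolvent by an operator of finite rank. Thus $\sigma_{ess}(H_S)\cap J=\emptyset$, contrary to Theorem \ref{essential}. \qed

Theorems \ref{essential} and \ref{unstable} together identify the frequencies whose spectral stability does not depend on the background.

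\begin{corollary}
Let $\beta\ne0$ and $F>0$. Then $H_S$ has pure point spectrum for every smooth periodic $W$ if and only if $F\in\pi^2\bQ$.
\end{corollary}

\begin{remark}\rm
For fixed $\beta$ and $W$, including $W=0$, the set of $F$ at which $H_S$ is not pure point is residual and has Hausdorff dimension zero. We do not describe this set explicitly, and we do not decide whether the energy is bounded at the resonant frequencies.
\end{remark}

\end{document}
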